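# Closed totally geodesic surfaces of every genus in hyperbolic knot complements

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every g ≥ 2 we construct infinitely many hyperbolic knots in S³ whose complements contain a closed embedded totally geodesic surface of genus g. The same holds in every closed orientable 3-manifold, and for any finite number of disjoint surfaces of prescribed genera.

## 1. Introduction

Menasco and Reid [MR] conjectured that no hyperbolic knot complement in S³ contains a closed embedded totally geodesic surface. The best previous results in the opposite direction are these.

* Leininger [Le] found, for every g ≥ 3 and ε > 0, a hyperbolic knot complement in S³ containing a closed embedded genus g surface with principal curvatures at most ε in absolute value. He also found totally geodesic surfaces of every even genus in two-component link complements.
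* DeBlois [De] found infinitely many knot complements in rational homology spheres containing closed embedded totally geodesic surfaces.
* DeBlois, Gharagozlou and Hoffman [DGH] disproved the conjecture with four knots in S³, found by a computer search among covers of prism orbifolds.

To my knowledge these four are the only known examples in S³, so only finitely many knots and finitely many genera were known to occur. We prove the following.

**Theorem A.** *Let M be a closed connected orientable 3-manifold, for example S³, and let g₁,…,g_r ≥ 2. There are infinitely many hyperbolic knots K ⊂ M such that M∖K contains pairwise disjoint, closed, embedded, totally geodesic surfaces of genera g₁,…,g_r. The complements can be chosen pairwise non-homeomorphic and of bounded volume.*

In particular, Leininger's theorem holds with ε = 0, and also for g = 2.

A *turnover* is a hyperbolic sphere with three cone points or cusps. We record their orders as labels in {2,3,…,∞}. Its hyperbolic structure is unique. A *block* is a compact hyperbolic 3-manifold that embeds topologically in S³ and has connected totally geodesic boundary which covers a turnover by a local isometry of orbifolds. Theorem A follows from the next two statements.

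**Theorem B.** *Let M be as above and let Z₁,…,Z_r be blocks. There are infinitely many hyperbolic knots in M, with pairwise non-homeomorphic complements of bounded volume, whose complements contain disjoint isometric copies of Z₁,…,Z_r.*

**Proposition C.** *For every g ≥ 2 there is a block with boundary of genus g.*

We glue the knot complement together from pieces whose geodesic boundaries cover turnovers. The use of turnover rigidity goes back to Adams [Ad], and appears in [Le] and [DGH].

The main new tool is Theorem 3.1, which produces such pieces with arbitrary topology. The pieces are irregular branched covers in which one branch arc moves only a small fraction of the sheets. Twisting that arc performs any desired Dehn surgery upstairs, in the spirit of Hilden [Hi] and Montesinos [Mo]. To obtain a knot rather than a link, we use a punctured sphere that covers different turnovers when viewed from its two sides. Related gluings of tangles appear in [CD].

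## 2. Results used

A compact orientable 3-manifold is *simple* if it is irreducible and ∂-irreducible, and every incompressible annulus or torus in it is ∂-parallel.

**(T1)** (Lickorish–Wallace, relative form; see [Ro].) Two compact connected oriented 3-manifolds with the same oriented boundary are related, rel boundary, by integral surgery on a link.

**(T2)** (Myers [My].) In a compact connected orientable 3-manifold with no sphere boundary components, every nonempty proper 1-manifold is homotopic rel boundary to one with simple exterior.

**(T3)** (Haken; see [JO].) A simple manifold contains, up to isotopy, only finitely many connected orientable incompressible, ∂-incompressible surfaces of a given Euler characteristic.

**(T4)** (Waldhausen [Wa].) An incompressible surface in F×I with boundary in F×{0} is parallel into F×{0}. Consequently, if a ∂-compression turns an incompressible surface P into ∂-parallel surfaces, then P is ∂-parallel, since it lies in a collar of the boundary.

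**(T5)** (Orbifold theorem [BLP].) A compact connected orientable irreducible atoroidal 3-orbifold with nonempty singular locus is geometric.

**(T6)** (Hyperbolic Dehn filling [Th1, DM].) Sufficiently long fillings of torus cusps of a finite-volume hyperbolic 3-orbifold are hyperbolic. Their volumes are bounded, and the lengths of the core geodesics tend to 0.

**(T7)** (Schur.) For N ≥ 8, H₂(A_N;ℤ) = ℤ/2. In the universal central extension, lifts of (12)(34) and (13)(24) do not commute, while lifts of even permutations with disjoint supports commute.

## 3. The realization theorem

Let N be a multiple of 12. Take finitely many oriented turnovers and fill in their cusps, so that each is a sphere with three labelled points. Call these points *ends*.

Let Σ be a closed oriented surface, possibly disconnected, with a branched covering onto the union of these spheres. We require it to have degree N over each sphere and to be branched only over ends. The *profile* of an end is the partition of N given by the local degrees over it.

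Suppose some of the ends labelled ∞ are *joined* in disjoint pairs. We call all this a *boundary datum* if the following hold.

* **(D1)** Over an end with finite label n, all local degrees equal n.
* **(D2)** In each profile, every part occurs an even number of times. The profile of each ∞-end contains the parts 1 and 2.
* **(D3)** Joined ends have the same profile.
* **(D4)** Some ∞-end is *soft*: N ≥ (m+1)s, where m is the least common multiple of its parts and s is the sum of its parts greater than 1.

The points of Σ over ∞-ends are *punctures*. By (D1), the turnover metrics pull back to a complete hyperbolic metric on Σ minus the punctures. Each turnover has a reflection fixing its ends, so we may always assume that the covering preserves orientation.

A *pairing* is a division of the punctures into pairs such that:

* the two members of a pair have the same local degree;
* they lie over the two ends of a joined pair, or both lie over the same unjoined end.

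Pairings exist by (D2) and (D3).

**Theorem 3.1.** *Fix a boundary datum, a pairing, and a compact connected oriented 3-manifold W with ∂W = Σ. There is a union τ ⊂ W of disjoint proper arcs, one joining each pair of punctures, with the following property. The manifold W∖τ has a complete finite-volume hyperbolic metric with totally geodesic boundary, each arc corresponds to a rank-one cusp, and the boundary metric is the pulled-back metric.*

*Moreover, there is a sequence of such τ for which the volumes are bounded and W∖τ contains closed geodesics of length tending to 0.*

The proof is in §6. We first deduce Theorem B.

## 4. Proof of Theorem B

We treat partitions as multisets. The union ∪ adds multiplicities, and 2λ is obtained by doubling each part of λ.

Call a partition λ of n with k parts *good* if:

* 12 divides n;
* all parts are powers of 2, and each occurs an even number of times;
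* the parts 1 and 2 occur;
* the largest part is at least 12k.

Let σ(λ) be the partition of n with 2k−2 parts equal to 2 and all other parts equal to 1.

**Lemma 4.1.** *For good λ there is a sphere S_λ and a branched covering S_λ → S² of degree n, branched only over 0, 1, ∞, with profiles λ, λ, σ(λ).*

*Proof.* Let λ₁,…,λ_{k−1} be the parts other than one largest part. In ℤ/n choose points u₁,v₁,…,u_{k−1},v_{k−1} in cyclic order, with v_i−u_i = λ_i and with a gap of at least 4 from each v_i to the next u. Let c(z) = z+1, and put

t = ∏(u_i v_i),  t′ = c³tc⁻³,  α = ct,  α′ = ct′ = c³αc⁻³.

The cycles of α are the intervals {u_i+1,…,v_i} and the complement J of their union. So α and α′ have type λ.

No two points in the support of t differ by 3. Hence α⁻¹α′ = tt′ has type σ(λ).

The cycle J+3 of α′ contains every u_i and every u_i+1, so it meets every cycle of α. Thus α and α′ define a connected cover. Its Euler characteristic is −n+k+k+(n−2k+2) = 2. ∎

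Regard S_λ as a cover of the turnover (∞,∞,∞), and join the ends 0 and 1. This is a boundary datum, because the end ∞ has m = 2 and s = 4k−4 and is therefore soft.

Apply Theorem 3.1 with W a ball and any pairing. We obtain a ball containing a union of arcs whose complement is hyperbolic, with totally geodesic boundary the punctured S_λ. Fix one such ball and call it the *cap* of S_λ. It has the following property.

(∗) For each part d of λ, some arc of the cap joins a puncture of degree d over 0 to a puncture of degree d over 1.

### The main datum

Let d_i be the degree with which ∂Z_i covers its turnover, and let D = d₁⋯d_r. For a large integer j, define

* λ = 6D copies of (1,1,2,4,…,2^j), a partition of n = 12D·2^j;
* κ = 6 copies of (1,1,2,4,…,2^{10});
* μ = λ ∪ 2λ;
* ν = (λ ∪ μ) with κ removed.

The partition κ has 72 parts and is good. The other three have O(j) parts and a part of size at least 2^j, and they are good for large j. Set N = 4n.

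The turnover (∞,∞,∞) covers the turnover (2,4,∞) with degree 4, and its cusps 0, 1, ∞ have degrees 2, 1, 1. Indeed, take the monodromies (12)(34) and (1234), whose product is a transposition.

Our datum consists of the following covers.

1. A copy of S_λ covers (2,4,∞) through the composite of these two coverings. The ∞-end ε₁ has profile 2λ ∪ λ ∪ σ(λ) = μ ∪ σ(λ).

2. A second copy of S_λ, together with S_μ, covers a turnover (∞,∞,∞) with ends ε₁′, ε₂, ε₃. The spheres S_ν and S_κ cover another, with ends ε₂′, ε₄, ε₅. We permute 0, 1, ∞ by Möbius maps so that the profiles are as follows.

| | ε₁′ | ε₂ | ε₃ |
|---|---|---|---|
| S_λ | σ(λ) | λ | λ |
| S_μ | μ | μ | σ(μ) |

| | ε₂′ | ε₄ | ε₅ |
|---|---|---|---|
| S_ν | ν | ν | σ(ν) |
| S_κ | κ | σ(κ) | κ |

3. For each i, a further turnover is covered by N/d_i copies of ∂Z_i.

Join ε₁ to ε₁′, and ε₂ to ε₂′. Conditions (D1)–(D3) hold by construction; note that N/4 and each N/d_i are even. At ε₅ we have m = 2^{10} and s = O(j), while N = 48D·2^j. So (D4) holds for large j.

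On each of the five spheres, including the one in item 1, the pulled-back metric is the boundary metric of its cap.

### Choosing the pairing

Given a pairing, join each pair of punctures by an abstract arc, called a *main arc*. The main arcs and the arcs of the five caps form a union of circles. Choose the pairing so that the number of circles is least. We claim that there is only one.

Say that a main arc has *type* (i,d) if it has an endpoint of local degree d over ε_i. If two main arcs of the same type lay on different circles, exchanging endpoints would give another pairing in which these circles are merged. So all main arcs of a given type lie on one circle.

Write (i,d) ≈ (i′,d′) when two types lie on the same circle. By (∗), the five caps give:

* (1,2d) ≈ (1,d) for d ∈ λ, from the sphere in item 1;
* (1,d) ≈ (2,d) for d ∈ μ;
* (2,d) ≈ (3,d) for d ∈ λ;
* (2,d) ≈ (4,d) for d ∈ ν;
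* (2,d) ≈ (5,d) for d ∈ κ.

The first line connects all types (1,d), and the second connects all types (2,d) to them. Each σ(·) has only the parts 1 and 2, and these occur in λ, ν and κ. So the last three lines reach all remaining types. This proves the claim.

### Gluing

A block embeds in a ball. We may therefore choose in M disjoint submanifolds consisting of N/d_i copies of each Z_i and five balls. Let W be the complement of their interiors. It is connected. Identify the five boundary spheres with the five spheres above, and apply Theorem 3.1 to W with the chosen pairing.

Put back the blocks with their hyperbolic metrics, and fill the spheres with their caps. The resulting manifold is M, and the arcs form a single knot K.

All gluings are isometries of totally geodesic boundaries. Horospherical annuli of one fixed small circumference in the rank-one cusps fit together into a torus. So M∖K has a complete finite-volume hyperbolic metric, and it contains the blocks isometrically.

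Finally, keep the caps fixed and use the sequence in Theorem 3.1 for W. The volumes are bounded and the systoles tend to 0. By Mostow–Prasad rigidity, infinitely many of the complements are distinct. ∎

## 5. Proof of Proposition C

Suppose a compact manifold Y ⊂ S³ has connected boundary and an ideal triangulation in which all edges have valence v. Suppose also that some unknot meets Y exactly in the edges of the triangulation.

The n-fold cyclic cover of S³ branched over this unknot is S³. The preimage Y_n of Y has connected boundary and an ideal triangulation with all valences equal to nv.

If nv > 6, realize every tetrahedron as the regular truncated hyperbolic tetrahedron with dihedral angle 2π/(nv). Then Y_n is compact and hyperbolic with totally geodesic boundary. The boundary is tiled by equilateral triangles with angles 2π/(nv), so it covers the turnover (2,3,nv). Thus Y_n is a block.

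**Odd genus.** Let Y be the figure-eight knot exterior with Thurston's triangulation [Th1]. It has two edges, both of valence 6. They are the crossing arcs at the two clasps, that is, the upper and lower tunnels of the 2-bridge presentation.

Join the two tunnels by two alternate descending strands of the knot. The resulting closed curve has one maximum and one minimum, so it is an unknot. It meets Y exactly in the two edges.

The surface ∂Y_n is an n-fold cover of a torus, totally branched over four points. Its genus is 2n−1, and any n ≥ 2 is allowed.

**Even genus.** We use the bipyramid description of Thurston's knotted Y ([Th2], [PZ]), and check what we need directly.

Take a bipyramid, made of two tetrahedra, with apices P, Q and equatorial vertices i ∈ ℤ/3. Glue its faces by

x_i : (P, i, i+1) ↦ (i−1, i, Q),

and truncate the vertices. Call the result Y. The edge cycle is

[P,i] → [i−1,i] → [i−1,Q] → [P,i+1],

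through x_i, x_{i−1} and x_i⁻¹. Hence Y is an orientable manifold with one edge, of valence 12. Its boundary is connected, with 2 vertices and 8 triangles, and so has genus 2.

The exterior H of the edge is a genus 3 handlebody whose meridian discs are the three glued faces. A meridian of the edge represents ∏ x_i x_{i−1} x_i⁻¹ in π₁H.

The truncation quadrilateral at the vertex i has two opposite sides identified by x_i. An arc between these sides closes up to a curve m_i ⊂ ∂Y∩∂H. The curves m_i are disjoint, and m_i crosses the i-th disc once and misses the others.

Attach 2-handles along m₀ and m₁. Then H becomes a solid torus, and the meridian of the edge represents the generator x₂ of its fundamental group. So Y becomes a ball in which the edge is an unknotted arc. Closing up this arc outside the ball gives the required unknot.

The surface ∂Y_n is an n-fold cover of a genus 2 surface, totally branched over two points. Its genus is 2n, and any n ≥ 1 is allowed. ∎

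## 6. Proof of Theorem 3.1

We first build a branched cover with the correct boundary and pairing (§§6.1–6.2). We then change its total space to W (§§6.3–6.4). Finally we make the base orbifold hyperbolic (§6.5).

### 6.1 The branch graph

We define a trivalent graph G with labelled edges. Start with one vertex for each turnover, with three half-edges corresponding to its ends. Call these vertices *hyperbolic*. Connect each pair of joined ends by an edge labelled ∞.

Continue every other half-edge, with label n ≤ ∞, to a new vertex with labels (n,2,2). Each of the two new edges labelled 2 is the *stem* of its own *tail*. A tail has three vertices p₁, p₂, p₃, and:

* the stem ends at p₁;
* there are edges p₁p₂ and p₂p₃ labelled 2;
* there are further edges p₁p₃ and p₂p₃ labelled 3.

So p₁ and p₂ have type (2,2,3), and p₃ has type (2,3,3). Every ∞-edge has an endpoint at a hyperbolic vertex.

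Let e be the edge at the soft end. Fix a *standard* embedding G ⊂ S³ in which each tail lies in a ball whose boundary meets G once, in the stem. Let B be S³ minus small open balls about the hyperbolic vertices. Identify ∂B with the spheres of the datum.

A *model* is an embedding of G that is standard except on e, together with a degree N covering p: V → B branched over G, such that:

* **(M1)** V is a compact oriented manifold, and over ∂B the covering is the given datum.
* **(M2)** Over each edge with finite label n, all local degrees equal n. The preimage τ of the ∞-edges is a union of arcs realizing the pairing.
* **(M3)** The monodromy ρ: Γ = π₁(B∖G) → S_N has image A_N.

Let O(G) be the orbifold obtained from B by deleting the closed ∞-edges and giving the other edges their labels as cone orders. In a model, V∖τ → O(G) is an orbifold covering.

Let x be a meridian of e, and let a = ρ(x). Then a has a 2-cycle, has even order m, and moves s sheets. Since a commutes with an odd permutation, every permutation with its cycle type is conjugate to it in A_N. These permutations generate A_N.

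### 6.2 Models exist

We first construct the cover over a regular neighbourhood U of G∪∂B in B. Near ∂B, use the datum.

At a tail vertex, use copies of the regular action of the local group S₃ or A₄. This is possible because 12 divides N.

At a vertex (n,2,2), the parts of the adjacent profile come in equal pairs, by (D2). For each pair of parts equal to d, use the regular action of the dihedral group of order 2d. The two edges labelled 2 act by its two generating reflections.

The resulting covers of the links of these non-hyperbolic vertices are unions of spheres, so they extend over the vertices by coning. When n = ∞, each sphere has exactly two points over the ∞-edge. So the lifts of that edge are connected in pairs at the vertex.

Along each edge, glue the covers by a bijection of sheets compatible with the meridian monodromies. Such a bijection can induce any length-preserving matching of cycles. We can therefore realize the pairing.

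All meridian monodromies are even. We can also make all gluing bijections even without changing the pairing. If the meridian monodromy has a cycle of even length, compose with that cycle when necessary. Otherwise the edge has a finite odd label, and we compose with the odd permutation that interchanges two of its cycles.

The cover of the closed surface T = ∂U∖∂B now defines a class in Ω₂(BA_N) = H₂(A_N) = ℤ/2. We arrange that this class vanishes. On a stem, number the sheets so that the meridian acts by (12)(34)(56)⋯. Composing the gluing with (13)(24) changes the class by that of the torus with these two commuting monodromies. The class of this torus is the commutator of their lifts, which is nontrivial by (T7). So one of the two gluings gives class zero.

Hence T bounds a compact oriented 3-manifold E′ over which the A_N-cover extends. By taking connected sums, including sums with copies of S¹×S², we make E′ connected and its monodromy onto A_N. We now have a branched cover of B′ = U∪E′.

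Apply (T1) to the exteriors of G−e in B′ and in B. This gives a framed link L ⊂ B′∖(G−e) on which surgery produces B with G−e in standard position. We may assume that L misses e.

Band-summing a component of L with a meridian of e is an isotopy in B′∖(G−e). It multiplies the monodromy of that component by an arbitrary conjugate of a^{±1}. So we may assume that every component of L has trivial monodromy. The cover then extends over the surgery, with the same monodromy group. This is a model.

We record a property shared by all models.

**Lemma 6.1.** *Γ is normally generated by x and the elements y^d, where y is a meridian of G and d is the length of a cycle of ρ(y).*

*Proof.* Pass to the quotient by these elements. Killing x erases e. The meridian of each stem then dies, because a sphere meets G−e only in one point of that stem.

At a vertex (2,2,3), killing one meridian of order 2 kills the other two meridians. Applying this at p₁ and p₂ kills all meridians of each tail. The relation at each vertex (n,2,2) then kills the meridian of its n-edge. The meridians of the edges between joined ends die because their profiles contain 1.

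Since B is simply connected, the quotient is trivial. ∎

### 6.3 Twisting

A *twisting disc* is an embedded disc Δ ⊂ int B that meets G transversely, in interior points of Δ lying on e, and satisfies ρ(∂Δ)^m = 1.

Let q be a multiple of m. Performing 1/q surgery on ∂Δ gives B again, with the strands of e through Δ twisted. The cover extends over the new solid torus, and it is unchanged near G∪∂B. So we obtain another model, with the same pairing.

Upstairs, a component of p⁻¹(∂Δ) of degree d undergoes 1/(q/d) surgery, with respect to the framing given by p⁻¹(Δ). This has two consequences.

* A disc component of p⁻¹(Δ) does not change V, up to homeomorphism rel boundary.
* An annulus component whose boundary curves have degrees d and d′ changes V by 1/(q/d+q/d′) surgery on its core, with the annulus framing.

An *e-arc* is an embedded arc γ ⊂ int B with endpoints on e and interior disjoint from G. Transporting meridians along γ from its two endpoints gives two *end permutations* of the sheets over γ. A thin band along γ is a disc Δ(γ) that meets e twice.

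Call γ *active* if its end permutations have a common 2-cycle and otherwise have disjoint supports. Then Δ(γ) is a twisting disc. Its preimage consists of discs and one annulus with boundary degrees (1,1). The core k(γ) of this annulus is the union of the two lifts of γ in the sheets of the common 2-cycle.

Call γ *neutral* if its end permutations have disjoint supports. Then Δ(γ) is a twisting disc whose preimage consists of discs.

### 6.4 Realizing every surgery

**Lemma 6.2.** *In any model, every free homotopy class of unoriented loops in V contains k(γ) for some active γ.*

*Proof.* Let π = π₁V. Let Ω be the fibre, over a base point of B∖G, of the composite Ṽ → V → B, where Ṽ is the universal cover. Then Γ acts transitively on Ω and commutes with the free action of π. The π-orbits correspond to the N sheets, and we call them sheets too.

If y is a meridian and a sheet lies in a d-cycle of ρ(y), then y^d fixes that sheet pointwise. This is because the lifted loop bounds a disc in V.

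Let 𝒳 be the set of conjugates of x^{±1}, and let Γ₀ be the normal subgroup that it generates.

*Step 1: Γ₀ is transitive on Ω.* It is transitive on sheets, so π is transitive on the set of Γ₀-orbits. An element of Γ that preserves one such orbit therefore preserves all of them. This applies to each normal generator in Lemma 6.1. So Γ preserves every Γ₀-orbit, and there is only one.

For a set I of at most two sheets, let Γ_I be generated by the elements of 𝒳 that fix the sheets in I. It fixes those sheets pointwise. Since s ≤ N−2, it induces the full alternating group on the remaining sheets.

*Step 2: for any sheet S, the group Γ_{ {S} } is transitive on Ω∖S.* Write ω ∼ ω′ if ω′ = yω ≠ ω for some y ∈ 𝒳. Such points lie in different sheets. Let I consist of those two sheets. After conjugating y by an element of Γ_I, we may assume that y also fixes any one prescribed third sheet.

Suppose that ω ∼ ω′ ∼ ω″, with the three points in different sheets. Choose y, y′ ∈ 𝒳 with yω = ω′, y′ω′ = ω″ and y′ω = ω. Then y′yy′⁻¹ω = ω″. So ω ∼ ω″.

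By Step 1, any two points of Ω∖S are connected by a ∼-path. Suppose the path contains ω ∼ ω′ ∼ ω″ with ω′ ∈ S. If ω and ω″ lie in different sheets, delete ω′. Otherwise choose η ∼ ω′ in a third sheet. Then ω ∼ η ∼ ω″, and we replace ω′ by η.

We obtain a path avoiding S. Each of its steps is realized by an element of 𝒳 that fixes S. This proves Step 2.

*Step 3.* A 2-cycle of a gives points ω₁, ω₂, in sheets S₁, S₂, that are interchanged by x. Let θ ∈ π. By Step 2 there is h ∈ Γ that fixes ω₂ and sends ω₁ to θω₁. Then x′ = hxh⁻¹ interchanges ω₂ and θω₁.

Conjugating x′ by an element of Γ_{ {S₁,S₂} }, we move the rest of its support off the support of a. Choose an e-arc γ through the base point with end meridians x and x′. It is active. The loop k(γ) lifts to a path from ω₁ through ω₂ to θω₁, so it represents θ^{±1}. ∎

**Lemma 6.3.** *In any model, every framed knot in V is isotopic to k(γ), with its annulus framing, for some active γ and some choice of the band Δ(γ).*

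*Proof.* Homotopic knots differ by isotopies and crossing changes. So for the knot type it suffices, by Lemma 6.2, to realize any crossing change on k(γ) = γ₁∪γ₂. Here γ₁ and γ₂ are the two lifts of γ.

A crossing change pushes a finger of the knot along a framed arc η and clasps it with the knot at the far end. Slide both endpoints of η into the interior of γ₁. By general position, p embeds η, and the interior of p(η) misses G∪γ.

Let η′ be the lift of p(η) that starts on γ₂. It does not end on γ₁, because η does. We arrange that it does not end on γ₂ either.

Suppose it does. Insert into p(η) a thin lasso around e whose monodromy fixes the sheet of η and moves the sheet of η′. The disc of the lasso can be chosen to miss γ, and it lifts homeomorphically in the sheet of η. So η changes only by an isotopy in the knot complement. The lift η′ now ends on a third lift of γ.

Now perform the finger move and clasp on γ itself, along p(η). This is a homotopy of γ in B∖G, so γ stays active. Upstairs, γ₁ undergoes the required crossing change. The finger of γ₂ clasps a lift that is not part of the knot, so it can be retracted.

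Finally, a half twist in the band Δ(γ) inserts two half twists of the same sign in the annulus. This changes the framing by ±1, so every framing occurs. ∎

**Lemma 6.4.** *There is a model with V ≅ W rel boundary.*

*Proof.* By (T1), it suffices to realize +1 surgery on an arbitrary framed knot k in an arbitrary model. Take the disc Δ given by Lemma 6.3. Twisting along Δ realizes 1/(2mu) surgery on k, for any integer u.

We now enlarge Δ to obtain odd denominators. Call a sheet *fresh* if its component of p⁻¹(Δ) maps homeomorphically to Δ.

Push a finger out of ∂Δ so that Δ meets e in one more point. The monodromy of the new meridian can be any permutation with the cycle type of a. Indeed, we can choose the homotopy class of the finger's path in B∖G freely, and any intersections of the path with Δ can be pushed off across ∂Δ.

Choose this permutation as follows. One of its 2-cycles interchanges a fresh sheet with a sheet on the second boundary curve of the annulus. The rest of its support consists of fresh sheets.

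The preimage of the enlarged disc again consists of discs and one annulus. The annulus has the same framed core, and the degree of its second boundary curve has increased by one. The degrees of the discs are cycle lengths of a.

Do this m−1 times. Before each step, at most ms sheets are not fresh, so (D4) provides enough fresh sheets. The final annulus has boundary degrees (1,m). All boundary degrees divide m, so we have a twisting disc. Twisting along it realizes 1/((m+1)v) surgery on k, for any integer v.

Since m is even, there are u and v with 2mu+(m+1)v = 1. Perform the first kind of twisting for k. In the resulting model, perform the second kind for a parallel copy of k. The combined effect is +1 surgery on k. ∎

### 6.5 Making the base hyperbolic

Fix a model with V ≅ W. We will twist along two neutral arcs so that O(G) becomes hyperbolic. This does not change V or the pairing.

**Choosing the arcs.** Let E be the exterior of G in S³. Choose a neutral e-arc γ, which is possible because N ≥ 2s. Choose also a system β of arcs connecting the components of ∂E. By (T2), after a homotopy rel endpoints, the exterior E₁ of γ∪β in E is simple. The homotopy preserves neutrality.

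In the exterior of γ in E, let C be the union of a boundary collar and a neighbourhood of β. Then C is connected. Its complement is a copy of E₁, which meets C along T₁ = ∂E₁.

Take an e-arc γ′ in C parallel to γ. It is neutral. By (T2), we may homotope it in C so that its exterior Λ in C is simple. Then

E\* = Λ ∪_{T₁} E₁

is the exterior of G∪γ∪γ′. It is simple, being the union of two simple manifolds along a closed surface of genus at least 2.

We can also arrange the following.

(†) No meridian of a finitely labelled edge is a boundary component of a connected orientable incompressible, ∂-incompressible surface in Λ with −2 ≤ χ < 0.

By (T3), only finitely many isotopy classes of curves occur as such boundary components. Choose a multicurve δ ⊂ ∂E that intersects every meridian essentially and avoids the endpoints of all our arcs. The Dehn twist along δ extends across the collar to a homeomorphism φ of C.

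Replace γ′ by φ^t(γ′), where t is a large multiple of N!. The arc remains neutral, because the t-th power of any loop has trivial monodromy. Its exterior remains simple. The images of each meridian under φ^{−t} eventually leave any finite set of isotopy classes. So (†) holds for large t.

**An auxiliary orbifold.** Let Δ and Δ′ be disjoint bands along γ and γ′. Remove ∂Δ and ∂Δ′ from O(G), and cut along the two resulting thrice-punctured spheres.

The result is O(G\*) for another labelled trivalent graph G\*. To obtain G\*, pinch together the two strands through each band, along a short new edge labelled ∞. This creates four new hyperbolic vertices, of type (∞,∞,∞), and balls about them are also removed in forming O(G\*). The exterior of G\* is E\*. The edge meridians form a pants decomposition of ∂E\*.

**Lemma 6.5.** *Let a sphere in S³ meet the edges of G\* transversely in b ≥ 1 points, whose labels satisfy ∑(1−1/n_i) ≤ 2. Let P be its intersection with E\*. Then b ≥ 2, and either P is ∂-parallel, or b = 4 and P is compressible.*

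*Proof.* We have b ≤ 4. If b = 3, at least two labels are finite. If b = 4, all labels equal 2.

Since E\* is ∂-irreducible, b ≠ 1, and P is incompressible when b ≤ 3. The case b = 2 follows because E\* is simple. So assume that b is 3 or 4 and that P is incompressible.

Isotope P to meet T₁ minimally. Since Λ and E₁ are simple, no piece of P is a disc or an annulus. Thus P∩T₁ is either empty or a single curve dividing P into two pairs of pants. In the second case both pieces meet ∂P, so both lie in Λ. This is impossible, because adjacent pieces lie on opposite sides of T₁. Hence P ⊂ Λ.

Consider any incompressible pair of pants in Λ that has a finitely labelled meridian as a boundary curve. By (†) it ∂-compresses. The result consists of incompressible annuli, which are ∂-parallel. By (T4), the pair of pants is ∂-parallel. This settles b = 3.

If b = 4, then P ∂-compresses by (†). The result is a pair of pants, possibly together with an annulus. The pair of pants retains two of the original boundary curves, so it is ∂-parallel by the previous paragraph. By (T4), P is ∂-parallel. ∎

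**Lemma 6.6.** *O(G\*) has a complete finite-volume hyperbolic structure with totally geodesic boundary.*

*Proof.* Let O be the compact orbifold obtained by removing open neighbourhoods of the ∞-edges. Write ∂O = R∪Q, where R consists of the truncated turnovers. The components of Q are annuli and discs with two cone points of order 2.

If P is ∂-parallel in Lemma 6.5, the sphere bounds a regular neighbourhood of a point on an edge (b = 2), of a vertex (b = 3), or of an edge (b = 4). In the last case the four outer labels are 2. The middle label is then finite, because every ∞-edge meets a hyperbolic vertex. So this sphere compresses as an orbifold.

Together with the simplicity of E\*, this shows:

1. O contains no bad 2-suborbifold, and every spherical one bounds a quotient of a ball.
2. Every closed orientable Euclidean 2-suborbifold of O is compressible.
3. R is incompressible. Here we use that every essential simple closed curve in R is a meridian of an ∞-edge.
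4. Every annulus, or disc with two cone points of order 2, whose boundary is essential in R is parallel into R or parallel to a component of Q.

Let Ô be the double of O along R. By (1), (3) and an innermost-disc argument, Ô is irreducible. An incompressible Euclidean 2-suborbifold of Ô must meet R, by (2). When the intersection is minimal, all its pieces are parallel to components of Q, by (4). So it is ∂-parallel, and Ô is atoroidal. By (T5), Ô is geometric.

The surface T₁ is incompressible in O. Indeed, a compressing disc with at most one cone point would give an essential disc in Λ or E₁, or an essential annulus in Λ. So π₁Ô contains a closed surface group of genus at least 2.

The boundary of Ô is nonempty and Euclidean. If Ô were not hyperbolic, its group would be virtually abelian or virtually the product of a free group with ℤ. Such groups contain no surface group of genus at least 2. Hence Ô is hyperbolic of finite volume. By Mostow–Prasad rigidity applied to the doubling involution, R is totally geodesic. ∎

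**End of the proof of Theorem 3.1.** Reglue the four new thrice-punctured spheres in pairs by isometries. This gives a complete finite-volume hyperbolic structure with totally geodesic boundary on O(G)∖(∂Δ∪∂Δ′).

Perform 1/q filling on both torus cusps, where q is a large multiple of m. By (T6), applied symmetrically to the double, the result is hyperbolic with totally geodesic boundary. It is the orbifold O(G_q) of the model obtained by twisting along Δ and Δ′.

Both arcs are neutral, so the total space of this model is still W. Pull back the hyperbolic metric under the orbifold covering

W∖τ_q → O(G_q).

The hyperbolic structure on a turnover is unique, so after an isotopy the boundary metric is the one prescribed by the datum. The arcs τ_q realize the pairing and correspond to the rank-one cusps.

The degree N does not depend on q. By (T6), the volumes are therefore bounded, and the lifts of the filling cores have lengths tending to 0. This proves Theorem 3.1, and with it Theorems B and A. ∎
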